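# The Algorithmic Threshold of Orthogonally Invariant Spin Glasses via Memory Approximate Message Passing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Incremental message passing optimizes the Sherrington–Kirkpatrick (SK) Hamiltonian as well as any Lipschitz algorithm can. However, both the algorithm and the matching converse rely on Gaussian couplings. This paper determines the threshold of Lipschitz algorithms for Ising spin glasses with orthogonally invariant couplings and any compactly supported limiting spectrum. The threshold is the value of a scalar martingale problem. It is attained in time $O(N^2)$ by an incremental memory approximate message passing (IMAMP) algorithm, which orthogonalizes each message against the whole past and replaces resolvents by polynomial filters. The converse uses gauge symmetry to turn an arbitrary Lipschitz algorithm into a martingale on a single instance. Finally, examples are given, including spectra for which the threshold is strictly below the true maximum.

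## I. Introduction

Consider the maximization of

$$H(\mathbf x)=\frac1{2N}\mathbf x^{\mathsf T}\mathbf J\mathbf x,\qquad \mathbf x\in\{-1,1\}^N, \tag{1}$$

where $\mathbf J=\mathbf O\boldsymbol\Lambda\mathbf O^{\mathsf T}$, the matrix $\mathbf O$ is Haar orthogonal, and the diagonal matrix $\boldsymbol\Lambda$ has limiting spectral law $\mu$. The semicircle law gives the SK model, the Marchenko–Pastur law gives the Hopfield model, and a two-point law gives the random orthogonal model (ROM) of Marinari, Parisi and Ritort [2]. We ask which energies can be reached as $N\to\infty$ by algorithms that depend stably on $\mathbf J$.

### A. Background

For Gaussian couplings the answer is known. Subag [3] optimized spherical models by a path of orthogonal increments. Montanari [4] treated the SK model by incremental approximate message passing (AMP). El Alaoui, Montanari and Sellke [5] extended this to mixed $p$-spin models through stochastic control. Huang and Sellke [6], [7] proved matching upper bounds for Lipschitz algorithms, using trees of correlated Gaussian instances.

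Related work includes a free-probability analysis of Hessian ascent [8] and a martingale form of the Parisi formula [9]. Algorithmic thresholds have also been studied for models built from a Gaussian data matrix [10], [11], a family that contains the Hopfield model. See [12] for a survey.

For general $\mu$, the results in [13]–[15] concern the replica-symmetric free energy and mean-field dynamics. Message passing for such matrices includes orthogonal/vector AMP (OAMP/VAMP) [16]–[18], the long-memory algorithms of [19], [20], and the memory AMP (MAMP) of Liu, Huang and Kurkoski [1]. These algorithms were designed for estimation or for solving mean-field equations.

To our knowledge, neither an optimal algorithm nor a tight converse was known for (1) with general $\mu$, or even for the ROM.

### B. Contributions

We carry the design principle of [1] from estimation to optimization and prove a matching converse. The main results concern the number $\mathrm{ALG}(\mu)$ defined in (4).

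- For every $\epsilon>0$, IMAMP reaches energy $\mathrm{ALG}(\mu)-\epsilon$ with a bounded number of matrix-vector products.
- A Lipschitz algorithm exceeds $\mathrm{ALG}(\mu)+\epsilon$ only with exponentially small probability. This is proved for even $N$.
- For an explicit family of two-point spectra, $\mathrm{ALG}(\mu)$ is strictly smaller than the maximum of (1).

The incremental construction follows [3]–[5]. The use of many orthogonal directions to obtain a uniform bound comes from [7], [21]. The main new device is the gauge martingale of Section VI, which removes the need for correlated instances.

## II. Preliminaries

### A. Problem Formulation

**Definition 1 (Lipschitz Algorithm).** An $L$-Lipschitz algorithm is a map $\mathcal A$ from the orbit $\{\mathbf O\boldsymbol\Lambda\mathbf O^{\mathsf T}\}$ to $[-1,1]^N$ such that

$$\|\mathcal A(\mathbf J)-\mathcal A(\mathbf J')\|\le L\sqrt N\,\|\mathbf J-\mathbf J'\|_F .$$

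It may use an independent random seed, provided the bound holds for each value of the seed.

For Gaussian couplings this is the scaling used in [6]. The class contains any fixed number of steps of gradient ascent or message passing with bounded Lipschitz nonlinearities.

### B. Assumptions

The eigenvalues $\lambda_1\le\dots\le\lambda_N$ are deterministic and lie in a fixed interval $[-K,K]$. Their empirical law tends to $\mu$, which is not a point mass, and $\lambda_N\to\lambda_+:=\max\operatorname{supp}\mu$. Random eigenvalues independent of $\mathbf O$ are handled by conditioning. The law of $\mathbf J$ is unchanged if $\mathbf O$ is taken Haar on $SO(N)$.

Adding a multiple of $\mathbf I$ to $\mathbf J$ shifts (1) by a constant, so we assume $\int\lambda\,d\mu=0$. Then $N^{-1}\sum_i|J_{ii}|\to0$ in probability.

Round any $\mathbf x\in[-1,1]^N$ to independent signs with means $x_i$. The change in $H$ has mean at most $N^{-1}\sum_i|J_{ii}|$ in absolute value and variance $O(1/N)$. Outputs in the solid cube are therefore sufficient.

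### C. The Threshold

For $w>\lambda_+$ let $G(w)=\int(w-\lambda)^{-1}d\mu(\lambda)$. Define

$$F(r)=\inf_{w>\lambda_+}\Big\{w-\frac{1-r^2}{G(w)}\Big\},\qquad |r|\le1. \tag{2}$$

A pair $(B,X)$ is *admissible* if, on some filtered probability space, $B$ is a standard Brownian motion, $X$ is a martingale, and

$$|X_s|\le1,\qquad \mathbb EX_s^2=s\qquad(0\le s\le1). \tag{3}$$

By Cauchy–Schwarz, $s\mapsto\mathbb E[X_sB_s]$ is 1-Lipschitz. Its derivative $\rho(s)$ is called the *profile* of the pair. Set

$$\boxed{\ \mathrm{ALG}(\mu)=\frac12\sup_{(B,X)\ \text{admissible}}\int_0^1F(\rho(s))\,ds.\ } \tag{4}$$

The set of profiles does not depend on $\mu$. The spectrum enters only through $F$.

### D. Known Results

Lipschitz constants on $SO(n)$ refer to the Frobenius norm. Let $\partial_{kl}$ denote differentiation along rotations in the coordinate plane $(k,l)$.

**Lemma 1 (Concentration and Spectral Gap [22], [23]).** Let $n\ge3$, and let $f$ be $\ell$-Lipschitz on $SO(n)$.

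(a) Under Haar measure, $\mathbb P(f\ge\mathbb Ef+\eta)\le e^{-cn\eta^2/\ell^2}$ and $\operatorname{Var}f\le C\ell^2/n$, with absolute constants $c,C>0$.

(b) The Brownian motion with generator $n^{-1}\sum_{k<l}\partial_{kl}^2$ has spectral gap $(n-1)/n$. If it starts at a fixed point, the variance of $f$ at time $t$ is at most $Ct\ell^2/n$.

**Lemma 2 (Strong Asymptotic Freeness [24]).** Let $\mathbf W$ be a GOE matrix with limiting spectrum $[-2,2]$. Let $\mathbf D_N$ be deterministic symmetric matrices of bounded norm, and let $\mathfrak s$ be a semicircular element free from $\mathbf D_N$. For every self-adjoint polynomial $P$ and every $\eta>0$, with probability tending to one, the spectrum of $P(\mathbf W,\mathbf D_N)$ lies within distance $\eta$ of that of $P(\mathfrak s,\mathbf D_N)$.

### E. Overview of MAMP

MAMP [1] alternates a linear estimator (LE) and a non-linear estimator (NLE). It replaces the matrix inverse of OAMP/VAMP by a recursion that only multiplies by the matrix. Because this creates memory, each new error is made orthogonal to all earlier input errors, which keeps the errors asymptotically Gaussian. We use both the polynomial filter and the orthogonalization against the whole past.

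## III. Incremental Memory AMP

Fix $T$, and let $Z_1,\xi_1,\dots,Z_T,\xi_T$ be independent standard Gaussian variables. A *design* consists of a Lipschitz function $f:\mathbb R^{2T}\to[-1,1]$ of these variables and polynomials $p_0,\dots,p_{T-1}$ satisfying

$$\int p_t\,d\mu=0,\qquad\int p_t^2\,d\mu=1. \tag{5}$$

Let $f_t=\mathbb E[f\mid Z_1,\xi_1,\dots,Z_t,\xi_t]$ and $n_0=\mathbb Ef$. For $1\le t\le T$, put

$$m_t=\mathbb E[fZ_t],\qquad h_t=f_t-f_{t-1}-m_tZ_t,\qquad n_t=(\mathbb Eh_t^2)^{1/2},\qquad\phi_t=h_t/n_t .$$

If $n_t=0$, take $\phi_t=\operatorname{sign}\xi_t$ instead.

*IMAMP:* Draw independent vectors $\boldsymbol\xi_t\sim\mathcal N(\mathbf 0,\mathbf I_N)$ and set $\mathbf u_0=\mathbf 1$. For $t=1,\dots,T$, compute

$$\text{LE: }\ \mathbf z_t=p_{t-1}(\mathbf J)\mathbf u_{t-1},\qquad\text{NLE: }\ \mathbf u_t=\phi_t(\mathbf z_1,\boldsymbol\xi_1,\dots,\mathbf z_t,\boldsymbol\xi_t), \tag{6}$$

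where scalar functions act entrywise. The output is

$$\mathbf x=f(\mathbf z_1,\boldsymbol\xi_1,\dots,\mathbf z_T,\boldsymbol\xi_T)=\sum_{t=0}^Tn_t\mathbf u_t+\sum_{t=1}^Tm_t\mathbf z_t\in[-1,1]^N. \tag{7}$$

The components play the following roles.

- Subtracting $f_{t-1}+m_tZ_t$ makes $\mathbf u_t$ asymptotically orthogonal to every earlier message.
- The condition $\int p_t\,d\mu=0$ does the same for $\mathbf z_{t+1}$.
- The non-linear part of increment $t$ and the linear part of increment $t+1$ add up to $(n_t+m_{t+1}p_t(\mathbf J))\mathbf u_t$. The filter shifts the weight of this vector toward large eigenvalues.

## IV. Main Properties of IMAMP

### A. Orthogonality and Asymptotic IID Gaussianity

Write $\mathbf a\simeq\mathbf b$ if $\|\mathbf a-\mathbf b\|/\sqrt N\to0$ in probability. Let $\mathbf s_t=\mathbf O^{\mathsf T}\mathbf u_t$.

**Theorem 1 (Asymptotic IID Gaussianity).** On an enlarged probability space there are independent standard Gaussian vectors $\mathbf g_t,\mathbf g_t'$, independent of the $\boldsymbol\xi_t$, such that $\mathbf z_t\simeq\mathbf g_t$ and $\mathbf s_t\simeq\mathbf g'_t$ for all $t\le T$.

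*Proof.* We use Haar conditioning as in [17], [18]. Put $\mathbf y_t=p_t(\boldsymbol\Lambda)\mathbf s_t$, so that $\mathbf z_{t+1}=\mathbf O\mathbf y_t$. Suppose the claim holds for $\mathbf z_1,\dots,\mathbf z_t$ and $\mathbf s_0,\dots,\mathbf s_{t-1}$.

Given the past, $\mathbf O$ maps $\mathbf s_j$ to $\mathbf u_j$ and $\mathbf y_j$ to $\mathbf z_{j+1}$ for $j<t$. Between the orthogonal complements of these vectors it is a Haar isometry.

The variables $1,Z_1,\phi_1,\dots,Z_t,\phi_t$ are orthonormal, and each $\phi_j$ is Lipschitz in the $Z$ variables. By the law of large numbers, the Gram matrix of $\mathbf u_0,\mathbf z_1,\dots,\mathbf z_t,\mathbf u_t$, divided by $N$, tends to the identity. Up to $\simeq$, the vector $\mathbf s_t$ is therefore uniform on a sphere of radius $\sqrt N$ in a subspace of bounded codimension. Hence $\mathbf s_t\simeq\mathbf g'_t$ for a fresh Gaussian vector.

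If $t<T$, then (5) shows that the normalized Gram matrix of $\mathbf s_0,\mathbf y_0,\dots,\mathbf s_t,\mathbf y_t$ also tends to the identity. The same argument applied to $\mathbf O\mathbf y_t$ gives $\mathbf z_{t+1}\simeq\mathbf g_{t+1}$. ∎

### B. State Evolution

**Proposition 1 (Energy).** Let $\psi_t=n_t+m_{t+1}p_t$ for $t<T$, and let $\psi_T=n_T$. Then, in probability,

$$H(\mathbf x)\to\frac12\sum_{t=0}^T\int\lambda\,\psi_t(\lambda)^2\,d\mu(\lambda). \tag{8}$$

*Proof.* By (7) and Theorem 1, $\mathbf O^{\mathsf T}\mathbf x\simeq\sum_t\psi_t(\boldsymbol\Lambda)\mathbf g'_t$. Apply the law of large numbers. ∎

### C. Optimality

**Theorem 2 (Achievability).** For every $\epsilon>0$ there is a design, depending only on $\mu$ and $\epsilon$, such that $\mathbb P\big(H(\mathbf x)\ge\mathrm{ALG}(\mu)-\epsilon\big)\to1$.

**Theorem 3 (Converse).** For all $L,\epsilon>0$ there is $c>0$ such that, for all large even $N$ and every $L$-Lipschitz algorithm $\mathcal A$,

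$$\mathbb P\big(H(\mathcal A(\mathbf J))\ge\mathrm{ALG}(\mu)+\epsilon\big)\le e^{-cN}.$$

The proofs are given in Sections V and VI.

### D. Complexity and Stability

IMAMP uses $\sum_t\deg p_t$ products with $\mathbf J$ and $O(TN)$ evaluations of fixed scalar functions. Its cost is thus $O(N^2)$, and it needs no eigendecomposition.

Since $f$ is bounded, induction in (6) gives $\|\mathbf u_t\|,\|\mathbf z_t\|\le C\sqrt N$ for every seed. A second induction shows that these vectors are $C\sqrt N$-Lipschitz in $\mathbf J$. IMAMP therefore satisfies Definition 1, and Theorems 2 and 3 identify the exact threshold of that class.

## V. Parameter Optimization

We first optimize the filters for a given profile, and then construct $f$.

### A. Optimization of the Filters

For $0\le r\le1$ let

$$F_0(r)=\sup_p\int\lambda\big(\sqrt{1-r^2}+r\,p(\lambda)\big)^2d\mu ,$$

where $p$ ranges over polynomials satisfying (5). The functions of $r$ inside the supremum are equicontinuous, so $F_0$ is continuous. By density of polynomials, $F_0(r)$ is also the supremum of $\int\lambda\psi^2d\mu$ over unit vectors $\psi\in L^2(\mu)$ with $(\int\psi\,d\mu)^2=1-r^2$.

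**Proposition 2 (Optimal Filter).** $F(r)=\max_{0\le r'\le|r|}F_0(r')$. In particular, $F$ is continuous and nonnegative.

*Proof.* For a unit vector $\psi$, Cauchy–Schwarz gives $(\int\psi\,d\mu)^2\le G(w)\int(w-\lambda)\psi^2d\mu$. Hence $F_0(r')\le F(r)$ whenever $r'\le|r|$. Also $F(0)\le\lim_{w\to\infty}(w-1/G(w))=0=F_0(0)$.

Now let $0<r\le1$. Let $\psi_w$ be the unit vector proportional to $(w-\lambda)^{-1}$, and put $a(w)=(\int\psi_w\,d\mu)^2$. Direct calculation gives

$$\int\lambda\psi_w^2\,d\mu=w-\frac{a(w)}{G(w)},\qquad\lim_{w\to\infty}a(w)=1 .$$

If $a(w)=1-r^2$ for some $w$, then $F_0(r)\ge F(r)$. Otherwise $a(w)>1-r^2$ for all $w$, and there are two cases.

If $\mu$ has an atom at $\lambda_+$, then $G(w)\to\infty$ as $w\downarrow\lambda_+$. So $\int\lambda\psi_w^2d\mu\to\lambda_+\ge F(r)$, which suffices.

If there is no atom, let $\chi_\eta$ be the normalized indicator of $(\lambda_+-\eta,\lambda_+]$. It tends weakly to zero as $\eta\downarrow0$. Put $c^2=(1-r^2)/a(w)$ and $\psi=c\psi_w+\sqrt{1-c^2}\chi_\eta$. As $\eta\downarrow0$, the norm of $\psi$ tends to 1, its squared mean tends to $1-r^2$, and

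$$\int\lambda\psi^2d\mu\to c^2w+(1-c^2)\lambda_+-\frac{1-r^2}{G(w)}\ge F(r)-(w-\lambda_+).$$

Use the continuity of $F_0$ and let $w\downarrow\lambda_+$. ∎

When the infimum in (2) is attained, the optimal filter is a resolvent. Let $\lambda^\dagger$ be the midpoint of the convex hull of $\operatorname{supp}\mu$, and let $\theta=(w-\lambda^\dagger)^{-1}$. The recursion $\mathbf v\leftarrow\theta(\mathbf J-\lambda^\dagger\mathbf I)\mathbf v+\theta\mathbf u$ produces polynomials that converge to this resolvent on $\operatorname{supp}\mu$. This is the long-memory filter of [1].

### B. Optimization of the NLE: Proof of Theorem 2

Take an admissible pair whose value in (4) is within $\epsilon/4$ of the supremum.

*Step 1: adjust the profile.* Let $\rho^*(s)$ be the smallest maximizer of $F_0$ on $[0,|\rho(s)|]$. Put $\vartheta=\rho^*/\rho$, with $0/0=0$. Replace $B$ by $\int\vartheta\,dB+\int\sqrt{1-\vartheta^2}\,dB'$, where $B'$ is an independent Brownian motion. The new profile is $\rho^*$. By Proposition 2, we may thus assume that $\rho\ge0$ and

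$$\tfrac12\int_0^1F_0(\rho(s))\,ds\ge\mathrm{ALG}(\mu)-\epsilon/4 .$$

*Step 2: discretize.* Let $Z_t=\sqrt T(B_{t/T}-B_{(t-1)/T})$. Generate $X_{t/T}$ from its conditional law, given $Z_1,\dots,Z_t$ and the earlier sampled values of $X$, using an independent Gaussian variable $\xi_t$. This represents $X_1$ as a measurable function $f$ with $f_t=X_{t/T}$.

Let $\rho_t$ be the average of $\rho$ on the $t$-th interval. By (3),

$$n_0=0,\qquad m_t=\rho_t/\sqrt T,\qquad n_t=\sqrt{(1-\rho_t^2)/T}.$$

The supremum of (8) over the filters is therefore

$$\frac1{2T}\sum_{t=1}^{T}F_0(\rho_t)+O\Big(\frac1T+\frac1T\sum_{t<T}|\rho_{t+1}-\rho_t|\Big).$$

As $T\to\infty$, this tends to $\frac12\int F_0(\rho)$, by $L^1$ convergence of the interval averages and $L^1$ continuity of translation. Fix a large $T$ and nearly optimal polynomials.

*Step 3: smooth.* Approximate $f$ in Gaussian $L^2$ by a Lipschitz function into $[-1,1]$. The numbers $m_t,n_t$ are continuous in $f$, and hence so is (8). Proposition 1 completes the proof. ∎

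## VI. Proof of the Converse

Condition on the seed. The map $\mathbf O\mapsto H(\mathcal A(\mathbf J))$ has a Lipschitz constant depending only on $K$ and $L$. By Lemma 1(a), it suffices to prove

$$\limsup_{N\text{ even}}\mathbb EH(\mathcal A(\mathbf J))\le\mathrm{ALG}(\mu) \tag{9}$$

for every sequence of deterministic $L$-Lipschitz algorithms. Below, $C$ denotes constants independent of $N$.

### A. A Uniform Spectral Bound

**Lemma 3.** Fix $w>\lambda_+$ and let $g=G(w)$. Let $\mathbf D_N$ be positive diagonal matrices of bounded norm with $N^{-1}\operatorname{tr}\mathbf D_N^{-1}\le g$. Then $\limsup\mathbb E\lambda_{\max}(\mathbf J-\mathbf D_N)\le w-1/g$.

*Proof.* We first prove an inequality in the spirit of [25]. If $a_1,a_2$ are free, positive and invertible with respect to a faithful tracial state $\varphi$, then

$$a_1+a_2\ge\big(\max_j\varphi(a_j^{-1})\big)^{-1}. \tag{10}$$

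In the free-product Hilbert space, let $E_j$ be the projection onto the closed span $\mathcal H_j$ of the vacuum and the reduced words that do not begin in the $j$-th algebra. Every word lies in $\mathcal H_1$ or $\mathcal H_2$, so $E_1+E_2\ge1$.

The space factors as $L^2(a_j)\otimes\mathcal H_j$. Here $a_j$ acts on the first factor, and $E_j$ projects that factor onto the constants. Cauchy–Schwarz gives $a_j\ge E_j/\varphi(a_j^{-1})$, and (10) follows.

Next we couple $\mathbf J$ to a GOE matrix, as in [26]. Let $\mathbf W=\mathbf O\operatorname{diag}(\omega_i)\mathbf O^{\mathsf T}$, where $\omega_1\le\dots\le\omega_N$ is an independent GOE spectrum. Let $\Phi$ be the semicircle distribution function. Let $Q$ be the quantile function of $\mu$, extended by $\lambda_+$ beyond 1. For $0<\eta<w-\lambda_+$ define the continuous function

$$\Theta(\omega)=\eta+\frac1\eta\int_\eta^{2\eta}Q(\Phi(\omega)+u)\,du\le\lambda_++\eta .$$

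Our assumptions give $\lambda_i\le Q(i/N+\eta/2)+\eta$ for all $i$ when $N$ is large. Also $\max_i|\Phi(\omega_i)-i/N|\to0$ in probability. Hence $\mathbf J\preceq\Theta(\mathbf W)$ with probability tending to one.

Approximate $\Theta$ uniformly on $[-3,3]$ by polynomials and apply Lemma 2. Then use (10) with $a_1=w-\Theta(\mathfrak s)$ and $a_2=\mathbf D_N$. This yields

$$\limsup\mathbb E\lambda_{\max}(\mathbf J-\mathbf D_N)\le w-1/\max\{g,\varphi(a_1^{-1})\}.$$

As $\eta\downarrow0$, the law of $\Theta(\mathfrak s)$ tends to $\mu$, so $\varphi(a_1^{-1})\to g$. ∎

For $\mathbf V\in\mathbb R^{N\times m}$ with rows $\mathbf V_i$, define $r(\mathbf V)=\frac1{N\sqrt m}\sum_i\|\mathbf V_i\|$.

**Lemma 4 (Uniform Bound).** For every $\epsilon>0$ there is $m_0$ with the following property. For each fixed $m\ge m_0$, with probability tending to one, all $\mathbf V$ with $\mathbf V^{\mathsf T}\mathbf V=N\mathbf I_m$ satisfy

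$$\frac1{Nm}\operatorname{tr}\mathbf V^{\mathsf T}\mathbf J\mathbf V\le F(r(\mathbf V))+\epsilon .$$

*Proof.* Note that $r(\mathbf V)\in[0,1]$. By compactness, finitely many values of $w$ attain (2) within $\epsilon/2$ for all such $r$. Fix one of them, put $g=G(w)$, and let $\eta>0$ be small.

Write $r=r(\mathbf V)$ and $\sigma_i=\|\mathbf V_i\|/\sqrt m$. Let $d_i$ be $\frac{r+\eta}{g(\sigma_i+\eta)}$ rounded up to a multiple of $\eta$, and put $\mathbf D=\operatorname{diag}(d_i)$. Since $\sum_i\sigma_i^2=N$,

$$\frac1N\operatorname{tr}\mathbf D^{-1}\le g,\qquad\frac1{Nm}\operatorname{tr}\mathbf V^{\mathsf T}\mathbf D\mathbf V\le\frac{r(r+\eta)}g+\eta . \tag{11}$$

The $d_i$ lie in a finite set depending only on $\eta$ and $g$. So at most $e^{C_1N}$ matrices $\mathbf D$ arise, with $C_1$ independent of $m$.

For a fixed $\mathbf D$, consider the average of the $m$ largest eigenvalues of $\mathbf J-\mathbf D$. It is $(2K/\sqrt m)$-Lipschitz in $\mathbf O$. Its mean is at most $w-1/g+o(1)$, uniformly in $\mathbf D$, because Lemma 3 applies to every sequence. By Lemma 1(a), it exceeds $w-1/g+2\eta$ with probability at most $e^{-cNm\eta^2/(4K^2)}$ when $N$ is large.

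For large $m$, a union bound covers all $\mathbf D$. Ky Fan's maximum principle and (11) then give

$$\frac1{Nm}\operatorname{tr}\mathbf V^{\mathsf T}\mathbf J\mathbf V\le w-\frac{1-r^2}g+3\eta+\frac\eta g .$$

Choose $\eta$ small and minimize over the finitely many $w$. ∎

### B. The Gauge Martingale

Give vector-valued functions of $\mathbf J$ the norm $\|\mathcal A\|_2^2=\mathbb E\|\mathcal A(\mathbf J)\|^2$. The formula

$$(\mathcal T_{\mathbf U}\mathcal A)(\mathbf J)=\mathbf U\mathcal A(\mathbf U^{\mathsf T}\mathbf J\mathbf U)$$

defines a norm-preserving representation of the orthogonal group. It preserves the law of the output energy, and $\mathcal T_{-\mathbf I}=-\mathrm{Id}$.

For a pair $e=\{k,l\}$, let $\mathbf S_e$ flip the signs of coordinates $k$ and $l$. Define the influence of $e$ as $I_e=\|\mathcal T_{\mathbf S_e}\mathcal A-\mathcal A\|_2^2$.

**Lemma 5.** There is a perfect matching of $\{1,\dots,N\}$ with $\sum_eI_e\le CN$.

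*Proof.* The map $\mathbf O\mapsto\mathcal A(\mathbf O\boldsymbol\Lambda\mathbf O^{\mathsf T})$ is $2KL\sqrt N$-Lipschitz. Its differential exists almost everywhere and has rank at most $N$. Hence $\sum_{k<l}\mathbb E\|\partial_{kl}\mathcal A\|^2\le8K^2L^2N^2$, where rotations act on $\mathbf O$ from the left.

The matrix $\mathbf S_e$ is the rotation by $\pi$ in the plane $(k,l)$. Integrating along this rotation and using Haar invariance gives $I_e\le2\pi^2\mathbb E\|\partial_{kl}\mathcal A\|^2+16$. The constant accounts for the two flipped output coordinates.

The sum of $I_e$ over all pairs is thus at most $CN^2$. Average over a uniformly random perfect matching. ∎

Let $\mathcal I$ be the union of the $\lceil\sqrt N\rceil$ pairs of largest influence in this matching. Let $\mathcal E$ be the set of remaining pairs. Each $e\in\mathcal E$ has $I_e\le C\sqrt N$, so

$$\sum_{e\in\mathcal E}I_e^2\le CN^{3/2}. \tag{12}$$

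Consider the group $\Gamma=SO(\mathcal I)\times\prod_{e\in\mathcal E}\{\mathbf I,\mathbf S_e\}$. It contains $-\mathbf I$, and each $\mathbf S_e$ with $e\in\mathcal E$ is central in it.

Let $\mathbf U_t$ be the process on $\Gamma$, started at $\mathbf I$, that runs the Brownian motion of Lemma 1(b) on $SO(\mathcal I)$ and independently flips each pair of $\mathcal E$ at rate one. Its spectral gap is at least $1/2$. Put $P_t=\mathbb E\,\mathcal T_{\mathbf U_t}$. Since $\mathcal T_{-\mathbf I}=-\mathrm{Id}$, the representation has no nonzero $\Gamma$-invariant vector. Decomposing it into irreducible representations gives $\|P_t\|\le e^{-t/2}$.

Fix $\tau>0$. The process

$$(\mathcal T_{\mathbf U_t}P_{\tau-t}\mathcal A)(\mathbf J)=\mathbb E\big[(\mathcal T_{\mathbf U_\tau}\mathcal A)(\mathbf J)\mid\mathbf J,(\mathbf U_{t'})_{t'\le t}\big],\qquad0\le t\le\tau,$$

is a martingale in a filtration where $\mathbf J$ is known at time zero. Let $\mathbf Y_t$ be this process with its coordinates in $\mathcal I$ set to zero. Outside $\mathcal I$ the group acts only by signs, so $\mathbf Y_t\in[-1,1]^N$. At time $\tau$, the removed part has squared norm at most $|\mathcal I|=o(N)$. Therefore

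$$\mathbb E\|\mathbf Y_0\|^2\le e^{-\tau}N,\qquad\mathbb EH(\mathbf Y_\tau)=\mathbb EH(\mathcal A(\mathbf J))+o(1). \tag{13}$$

### C. Concentration Along the Martingale

**Lemma 6.** Fix $k$, and let $\Psi$ be continuous on $[-1,1]^{k+1}$ with $\Psi(-y)=\Psi(y)$. Then, uniformly over $0=t_0\le\dots\le t_k\le\tau$, the variance of

$$\Xi=\frac1N\sum_{i=1}^N\Psi\big(Y_{t_0}(i),\dots,Y_{t_k}(i)\big)$$

tends to zero.

*Proof.* By uniform approximation, assume that $\Psi$ is an even polynomial. The variable $\Xi$ depends on three independent sources: $\mathbf O$, the $k$ increments in $SO(\mathcal I)$, and the sign increments $\varsigma_{e,d}$ for $e\in\mathcal E$ and $1\le d\le k$.

First fix the signs. Each $P_t\mathcal A$ is an average of $L\sqrt N$-Lipschitz maps. So $\Xi$ is $C$-Lipschitz in $\mathbf O$ and in each rotation increment. Lemma 1 and tensorization of variance give $\operatorname{Var}(\Xi\mid\varsigma)\le CN^{-1/2}$.

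Now flip one sign $\varsigma_{e,d}$. For $j\ge d$, this replaces $\mathbf Y_{t_j}$ by

$$\mathbf Y'_{t_j}(\mathbf J)=\mathbf S_e\mathbf Y_{t_j}(\mathbf S_e\mathbf J\mathbf S_e).$$

Define $\mathbf Y'_{t_j}$ by the same formula for $j<d$. The operator $\mathcal T_{\mathbf S_e}$ commutes with the contractions $\mathcal T_{\mathbf U_t}$ and $P_t$. Hence $\mathbb E_{\mathbf J}\|\mathbf Y'_{t_j}-\mathbf Y_{t_j}\|^2\le I_e$ for every $j$.

For $a,b\in\{0,1\}$, let $\Xi_{ab}$ be the statistic computed with primes at the times $j<d$ if $a=1$, and at the times $j\ge d$ if $b=1$. The substitution $\mathbf J\mapsto\mathbf S_e\mathbf J\mathbf S_e$ preserves the law of $\mathbf J$. It exchanges primed and unprimed vectors, up to a common factor $\mathbf S_e$ that has no effect because $\Psi$ is even. Thus $\mathbb E_{\mathbf J}\Xi_{11}=\mathbb E_{\mathbf J}\Xi_{00}$ and $\mathbb E_{\mathbf J}\Xi_{10}=\mathbb E_{\mathbf J}\Xi_{01}$.

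The effect of the flip is therefore a mixed second difference. Since $\Psi$ has bounded Hessian on the cube,

$$2\big|\mathbb E_{\mathbf J}(\Xi_{01}-\Xi_{00})\big|=\big|\mathbb E_{\mathbf J}(\Xi_{00}-\Xi_{01}-\Xi_{10}+\Xi_{11})\big|\le\frac CN\sum_j\mathbb E_{\mathbf J}\|\mathbf Y'_{t_j}-\mathbf Y_{t_j}\|^2\le\frac{CI_e}N .$$

The Efron–Stein inequality and (12) give $\operatorname{Var}\mathbb E[\Xi\mid\varsigma]\le CN^{-2}\sum_{e\in\mathcal E}I_e^2\le CN^{-1/2}$. ∎

### D. Passage to the Scalar Problem

*Step 1: a limiting martingale.* The function $q_N(t)=\mathbb E\|\mathbf Y_t\|^2/N$ is continuous and nondecreasing. Pass to a subsequence that attains the limsup in (9) and satisfies $q_N(0)\to q_0$ and $q_N(\tau)\to q_1$. By (13), $q_0\le e^{-\tau}$. If $q_1=q_0$, the limsup is at most $Ke^{-\tau}/2$ and (16) below holds. Assume therefore that $q_1>q_0$.

For dyadic $u\in[0,1]$, choose nondecreasing times $t_N(u)$ with $t_N(0)=0$, $t_N(1)=\tau$ and

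$$q_N(t_N(u))=(1-u)q_N(0)+uq_N(\tau).$$

Take a uniformly random coordinate of $\mathbf Y_{t_N(u)}$ and multiply the whole path by one independent fair sign. This is a centered martingale in $[-1,1]$.

Along a further subsequence, all its finite-dimensional laws converge. The limit is a bounded $L^2$-continuous martingale on the dyadic points. After an affine change of time, it extends to a centered càdlàg martingale $(X_s)_{q_0\le s\le q_1}$ with $|X_s|\le1$ and $\mathbb EX_s^2=s$.

*Step 2: the energy bound.* Fix $\epsilon>0$. Let $n$ and $m\ge m_0$ be powers of two, and put $\delta=(q_1-q_0)/n$. Divide $[q_0,q_1]$ into $n$ equal blocks of $m$ equal steps each. Let $v_b$ be the sum of the squared increments of $X$ over the steps in block $b$.

Let $\mathbf V_b$ have as columns the corresponding $m$ increments of $\mathbf Y$, multiplied by $\sqrt{m/\delta}$. Since $\mathbf J$ is known at time zero, the cross terms between increments have mean zero. Thus

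$$2\mathbb EH(\mathbf Y_\tau)=2\mathbb EH(\mathbf Y_0)+\delta\sum_{b=1}^n\frac{\mathbb E\operatorname{tr}\mathbf V_b^{\mathsf T}\mathbf J\mathbf V_b}{Nm}.$$

By Lemma 6, $\mathbf V_b^{\mathsf T}\mathbf V_b/N\to\mathbf I_m$ and $r(\mathbf V_b)\to\mathbb E\sqrt{v_b/\delta}$ in probability. Right multiplication by a matrix tending to $\mathbf I_m$ makes the first relation exact, so Lemma 4 applies. By (13) and bounded convergence,

$$2\limsup\mathbb EH(\mathcal A(\mathbf J))\le Ke^{-\tau}+\epsilon+\delta\sum_{b=1}^nF\big(\mathbb E\sqrt{v_b/\delta}\big). \tag{14}$$

As $m\to\infty$, $v_b$ tends in probability to the increment of the quadratic variation $[X]$ over block $b$. Next let $n\to\infty$. By Lebesgue's differentiation theorem, these increments divided by $\delta$ tend almost everywhere to the derivative $\sigma_s^2$ of $[X]$.

In both limits the square roots are bounded in $L^2$, so they converge in $L^1$. Since $F$ is continuous, the last term of (14) tends to

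$$\int_{q_0}^{q_1}F(\mathbb E\sigma_s)\,ds. \tag{15}$$

*Step 3: an admissible pair.* The jump part of $[X]$ has derivative zero almost everywhere. We may therefore take $\sigma^2$ to be the upper left derivative of $\langle X^c\rangle$, where $X^c$ is the continuous martingale part. This version is predictable, and the singular part of $d\langle X^c\rangle$ is carried by $\{\sigma=\infty\}$.

Let $E=\{0<\sigma<\infty\}$. With an independent Brownian motion $B'$, put

$$dB=\mathbf 1_E\,\sigma^{-1}dX^c+\mathbf 1_{E^c}\,dB'.$$

By Lévy's characterization, $B$ is a Brownian motion. Also $d\langle X,B\rangle=\sigma\,ds$, so the profile on $[q_0,q_1]$ is $\mathbb E\sigma_s$.

It remains to extend the pair to $[0,1]$. On $[0,q_0]$, let $X$ jump from 0 to the centered variable $X_{q_0}$ at an independent uniform time. On $[q_1,1]$, let it jump at an independent uniform time to a sign with conditional mean $X_{q_1}$. Extend $B$ by independent increments. The extended pair satisfies (3).

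Because $F\ge0$, the integral (15) is at most $2\,\mathrm{ALG}(\mu)$. Letting $\epsilon\downarrow0$, we obtain

$$\limsup\mathbb EH(\mathcal A(\mathbf J))\le\mathrm{ALG}(\mu)+Ke^{-\tau}/2. \tag{16}$$

Let $\tau\to\infty$. This proves (9) and Theorem 3. ∎

## VII. Examples

### A. Standard Ensembles

Let $W$ be a Brownian motion. The martingale $\mathbb E[\operatorname{sign}W_1\mid W_u]$ has variance $s=\frac2\pi\arcsin u$. Its covariance with $W_u$ is $u\sqrt{2/\pi}$. Indexing it by $s$ and setting $dB=\sqrt{ds/du}\,dW$ gives an admissible pair with $\rho(s)^2=\cos(\pi s/2)$. Table I lists the resulting bounds.

**Table I. The function $F$ and explicit achievable energies**

| Model | $F(r)$ for $0\le r\le1$ | Lower bound on $\mathrm{ALG}$ |
|---|---|---|
| SK | $2r$ | $0.7627$ |
| Centered Hopfield, $\alpha N$ patterns | $2\sqrt\alpha\,r+r^2$ | $0.7627\sqrt\alpha+1/\pi$ |
| ROM, $\mu=\frac12(\delta_{-1}+\delta_1)$ | $2r\sqrt{1-r^2}$ if $r^2\le\frac12$, and $1$ otherwise | $\frac13+\frac{\sqrt3-\ln(2+\sqrt3)}\pi>0.4654$ |

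For SK, (4) becomes $\sup\mathbb E[X_1B_1]$, a martingale form of the known threshold [5], [6]. It is at most the Parisi constant, numerically $0.7632$.

Every profile satisfies $\int\rho^2=\mathbb E[X_1\int\rho\,dB]\le(\frac2\pi\int\rho^2)^{1/2}$, so $\int\rho^2\le2/\pi$. The Hopfield threshold is therefore at most $\sqrt\alpha\,\mathrm{ALG}_{\rm SK}+1/\pi$, which nearly matches the table.

### B. A Gap Between the Threshold and the Maximum

Let $\mathbf G$ be a $\lfloor\beta N\rfloor\times N$ standard Gaussian matrix. Let $\boldsymbol\Pi$ be the projection onto its row space, and put $\mathbf J=\beta\mathbf I-\boldsymbol\Pi$. This is an ROM with unequal multiplicities. The following gap is related to that of the symmetric binary perceptron [27].

**Proposition 3.** For $0<\beta\le1/16$, with probability tending to one,

$$\mathrm{ALG}(\mu)\le\frac\beta2-\frac{\beta^3}{6144}<\frac\beta2-4\beta\,4^{-1/\beta}\le\max_{\mathbf x\in\{-1,1\}^N}H(\mathbf x).$$

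*Proof.* For $r\ge0$, Proposition 2 gives

$$F(r)=\beta-\big(\sqrt{\beta(1-r^2)}-r\sqrt{1-\beta}\big)_+^2\le\beta-(\sqrt\beta-2r)_+^2 .$$

As in Section V-B, we may assume $\rho\ge0$. Put $\Delta=X_1-X_{1-\delta}$. Since $X_1=\pm1$, we have $\mathbb E|\Delta|=\mathbb E\Delta^2=\delta$, and hence $\mathbb E|\Delta|^{4/3}\le\delta$. Hölder's inequality gives

$$\frac1\delta\int_{1-\delta}^1\rho\,ds=\frac1\delta\mathbb E[\Delta(B_1-B_{1-\delta})]\le(3\delta)^{1/4}.$$

Take $\delta=\beta^2/768$, so that the right side equals $\sqrt\beta/4$. Jensen's inequality yields $\int F(\rho)\le\beta-\delta\beta/4$. This is the first inequality. The second is elementary.

For the third, we use the following theorem [28]. If $Z$ is standard Gaussian and $\mathbb P(|Z|\le\kappa)>2^{-1/\beta}$, then with probability tending to one some sign vector satisfies $\|\mathbf G\mathbf x\|_\infty\le\kappa\sqrt N$.

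The condition holds for $\kappa=2\cdot2^{-1/\beta}$. Since $\lambda_{\min}(\mathbf G\mathbf G^{\mathsf T})/N\to(1-\sqrt\beta)^2\ge9/16$, this vector has $\|\boldsymbol\Pi\mathbf x\|^2/(2N)\le4\beta\,4^{-1/\beta}$ with probability tending to one. ∎

## VIII. Conclusions

Formula (4) is the threshold of Lipschitz algorithms for orthogonally invariant Ising spin glasses without an external field. Polynomial filters and orthogonalization against the whole past attain it in quadratic time. The gauge martingale shows, along even $N$, that no Lipschitz algorithm does better. We make no claim about all polynomial-time algorithms, and we do not characterize the spectra for which (4) equals the true maximum.

## References

[1] L. Liu, S. Huang, and B. M. Kurkoski, "Memory approximate message passing," arXiv:2106.02237, 2021.

[2] E. Marinari, G. Parisi, and F. Ritort, "Replica field theory for deterministic models II," *J. Phys. A*, 1994.

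[3] E. Subag, "Following the ground states of full-RSB spherical spin glasses," *Comm. Pure Appl. Math.*, 2021.

[4] A. Montanari, "Optimization of the Sherrington–Kirkpatrick Hamiltonian," *FOCS*, 2019.

[5] A. El Alaoui, A. Montanari, and M. Sellke, "Optimization of mean-field spin glasses," *Ann. Probab.*, 2021.

[6] B. Huang and M. Sellke, "Tight Lipschitz hardness for optimizing mean field spin glasses," *Comm. Pure Appl. Math.*, 2025.

[7] B. Huang and M. Sellke, "Algorithmic threshold for multi-species spherical spin glasses," preprint, 2023.

[8] D. Jekel, J. S. Sandhu, and J. Shi, "Potential Hessian ascent: The Sherrington–Kirkpatrick model," *SODA*, 2025.

[9] J.-C. Mourrat, "Un-inverting the Parisi formula," preprint, 2023.

[10] A. Montanari and K. Zhou, "Replica symmetry breaking and algorithmic thresholds in empirical risk minimization under multi-index model," arXiv:2606.28573, 2026.

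[11] B. Huang, M. Sellke, and N. Sun, announced work on algorithmic thresholds for random perceptron models.

[12] A. Montanari, "Spin glass concepts in computer science, statistics, and learning," arXiv:2602.23326, 2026.

[13] B. B. Bhattacharya and S. Sen, "High temperature asymptotics of orthogonal mean-field spin glasses," *J. Stat. Phys.*, 2016.

[14] Z. Fan and Y. Wu, "The replica-symmetric free energy for Ising spin glasses with orthogonally invariant couplings," *Probab. Theory Related Fields*, 2024.

[15] Z. Fan, T. Misiakiewicz, L. Wang, and G. G. Wen, "Dynamical mean-field limit and replica-symmetric free energy for the orthogonally-invariant SK model," arXiv:2607.10102, 2026.

[16] J. Ma and L. Ping, "Orthogonal AMP," *IEEE Access*, 2017.

[17] S. Rangan, P. Schniter, and A. K. Fletcher, "Vector approximate message passing," *IEEE Trans. Inf. Theory*, 2019.

[18] K. Takeuchi, "Rigorous dynamics of expectation-propagation-based signal recovery from unitarily invariant measurements," *IEEE Trans. Inf. Theory*, 2020.

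[19] M. Opper, B. Çakmak, and O. Winther, "A theory of solving TAP equations for Ising models with general invariant random matrices," *J. Phys. A*, 2016.

[20] Z. Fan, "Approximate message passing algorithms for rotationally invariant matrices," *Ann. Statist.*, 2022.

[21] E. Subag, "Free energy landscapes in spherical spin glasses," *Duke Math. J.*, 2024.

[22] E. Meckes, *The Random Matrix Theory of the Classical Compact Groups*. Cambridge Univ. Press, 2019.

[23] D. Bakry, I. Gentil, and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*. Springer, 2014.

[24] Z. Fan, Y. Sun, and Z. Wang, "Principal components in linear mixed models with general bulk," *Ann. Statist.*, 2021.

[25] F. Lehner, "Computing norms of free operators with matrix coefficients," *Amer. J. Math.*, 1999.

[26] B. Collins and C. Male, "The strong asymptotic freeness of Haar and deterministic matrices," *Ann. Sci. Éc. Norm. Supér.*, 2014.

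[27] D. Gamarnik, E. C. Kızıldağ, W. Perkins, and C. Xu, "Algorithms and barriers in the symmetric binary perceptron model," *FOCS*, 2022.

[28] E. Abbe, S. Li, and A. Sly, "Proof of the contiguity conjecture and lognormal limit for the symmetric perceptron," *FOCS*, 2021.
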